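\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newcommand{\para}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cC}{\mathcal C}
\newcommand{\an}{^{\mathrm{an}}}\newcommand{\dd}{\mathrm d}
\newcommand{\EE}{\mathbf E}\newcommand{\LV}{\mathbf{LV}}
\DeclareMathOperator{\cd}{cd}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\Tr}{Tr}

\title{Formal Functions and Analytic Cohomology on Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

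\begin{abstract}
Let $U$ be a quasi-projective complex scheme of dimension $n$, with arbitrary singularities. We prove that if $U$ has cohomological dimension less than $n-1$, then $H^{n-1}(U\an,\cF\an)=0$ for every coherent algebraic sheaf $\cF$. Hence in dimension at most three, passing to the associated analytic space never raises the cohomological dimension of algebraic sheaves. For quasi-projective threefolds this answers a question which goes back to Hartshorne.

The main step is a linear estimate for formal functions along the boundary of $U$. It shows also that the hypothesis on $U$ is equivalent to a single extension property, for one line bundle on one infinitesimal neighborhood.
\end{abstract}

\maketitle

\section*{Introduction}

Our main result is the Comparison Theorem (0.3). It says that in the two highest degrees, the vanishing of all algebraic coherent cohomology of a quasi-projective scheme forces the vanishing of the corresponding analytic cohomology. In the highest degree this is a theorem of Siu. The next degree is the one which duality ties to formal functions, and for threefolds it is the only one at issue.

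The duality between local cohomology and completion, in the form of Formal Duality \cite[\S5.3]{AJL}, translates the cohomology of an open subset of a projective variety into that of the formal completion along its complement. Algebraic vanishing then becomes the solvability of certain linear equations in formal power series. Analytic vanishing is a matter of convergence, on which duality is silent; and formal solvability does not in general entail convergence, as the operator $1-x^2\,d/dx$ shows. What we need is a quantitative form of the formal statement, and this is supplied by Theorem (0.4).

\medskip
Here is the notation. For a scheme $U$ of finite type over $\CC$, set
\begin{equation*}
\cd(U):=\sup\{\,i\mid H^i(U,\cF)\ne0\text{ for some coherent }\cF\,\},\tag{0.1}
\end{equation*}
and denote by $U\an$ and $\cF\an$ the associated analytic objects.

\para{(0.2).} Most of the work is done in the following situation. $X$ is a normal integral projective $\CC$-scheme of dimension $n\ge2$; $D\ne0$ is an effective Cartier divisor on $X$; and $U=X\setminus D$. We fix a very ample invertible sheaf $L$ such that $L(D)$ and $L(-D)$ are ample, and a projective resolution $\pi\colon M\to X$ which is an isomorphism over the smooth locus. Pullbacks of $L$ and $D$ are denoted by the same letters. As a scheme, $kD$ always means the closed subscheme of $M$ defined by $\cO_M(-kD)$. For $N\ge k\ge1$ and $m\in\ZZ$, consider the condition
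\[
\EE(m,k,N):\quad\text{every section of $L^m$ over $ND$ agrees on $kD$ with a section over $M$.}
\]

\begin{stmt}{Theorem (0.3)}
Let $U$ be a quasi-projective $\CC$-scheme and $\cF$ a coherent $\cO_U$-module whose support has dimension $n$. Then
\[
H^i(U\an,\cF\an)=0\qquad\text{for all $i>\cd(U)$ such that $i\ge n-1$.}
\]
\end{stmt}

If $\cd(U)=0$ then $U$ is affine and Cartan's Theorem B applies. Therefore:

\begin{stmt}{Corollary (0.3.1)}
If $U$ is a quasi-projective $\CC$-scheme of dimension at most $3$, then $H^i(U\an,\cF\an)=0$ for all $i>\cd(U)$ and all coherent $\cO_U$-modules $\cF$.
\end{stmt}

In the next theorem, $m_0$ and $k_0$ are the integers defined in (1.1). They depend only on $X$, $L$ and $\pi$.

\begin{stmt}{Theorem (0.4)}
In the situation $(0.2)$, the following are equivalent.
\begin{enumerate}
\item $\cd(U)\le n-2$.
\item $\EE(m_0,k_0,N)$ holds for some $N$.
\item There is a $C$ such that $\EE(m,j,Cj)$ holds whenever $j\ge1$ and $|m|\le j$.
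\item For every coherent $\cO_X$-module $\cF$ there is a $C$ such that the natural map
\[
H^i\bigl(X,\cF\otimes L^m(jD)\bigr)\longrightarrow H^i\bigl(X,\cF\otimes L^m(CjD)\bigr)
\]
is zero whenever $i\ge n-1$, $j\ge1$ and $|m|\le j$.
\end{enumerate}
\end{stmt}

The proofs occupy \S\S1--5. Their plan is explained in \S2.

\para{Remarks (0.5).} \textbf{(a)} The comparison of the two cohomologies on non-complete varieties was taken up by Hartshorne, see \cite[Chap.~VI]{H2} and \cite{H3}, and with it the question whether the analytic cohomological dimension can exceed the algebraic one. It can be smaller, by Serre's example of a Stein surface which is not affine. Surfaces were treated by Umemura \cite{U}. For open subsets of projective space the group $H^{n-1}$ was studied by Barth and by Col\c toiu \cite{C}; and when the boundary has suitable convexity properties one has the theory of Andreotti and Grauert \cite{AG}. In Theorem (0.3) nothing is assumed about the boundary or the ambient variety.

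\textbf{(b)} Condition (1) in (0.4) has long been connected with formal functions \cite{H1}, \cite{HM}. For Gorenstein $X$, smooth along the boundary, Speiser \cite{Sp} showed that it holds if and only if the boundary is G3 and meets every divisor. These results give no bound for $N$ in terms of $m$ and $k$. Nor is a bound to be had from general finiteness properties of local cohomology, which over singular rings can fail badly \cite{BM}.

\textbf{(c)} We do not settle Hartshorne's question in all dimensions. The first case left open is that of $H^2$ on a fourfold with $\cd(U)=1$. The obstacle is \S3, which uses the multiplication of formal functions. Nor do we treat coherent analytic sheaves which are not algebraic, or schemes which are not quasi-projective.

\textbf{(d)} Several ideas are borrowed. Lemma (1.4) is an inequality of Izumi's type \cite{I}. Proposition (3.1) is an analogue of the construction by Davenport and Schmidt \cite{DS} of polynomials with a small value and a large derivative; it is proved by counting leading exponents, as in the theory of Okounkov bodies \cite{LM}. The argument of (4.2) is a quantitative version of the familiar link between the G3 property and connectedness of inverse images. In \S5 we combine Siegel's lemma with the commutator device in Joseph's proof of Bernstein's inequality \cite[Chap.~9]{Co}. For the vanishing theorems of Kawamata--Viehweg, Nadel, Grauert--Riemenschneider and Fujita we refer to \cite{Lz}.

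\section*{1. Duality and linear vanishing}

Until further notice we are in the situation (0.2).

\para{(1.1).} Prime divisors of $X$ are identified with their strict transforms on $M$. The degree of such a divisor $E$ is $\deg E:=E\cdot L^{n-1}\ge1$. With $\delta:=L^n$, a nonzero section of $L^t$ has order at most $t\delta$ along $E$.

Fix $b\ge1$ such that $\pi_*\omega_M$, $\pi_*(\omega_M^{-1})$ and $\pi_*T_M$ become globally generated after tensoring with $L^b$. Given finitely many prime divisors of $X$, there is then a map $\gamma\colon\omega_M\to L^b$ vanishing along none of them. The degree $b'\ge0$ of the divisor of $\gamma$ on $X$ does not depend on $\gamma$. Set
\[
m_0:=n+2+b,\qquad k_0:=(m_0+5)\delta+2b'.
\]
Fix a component $D_1$ of the divisor $D$ on $X$. Let $v_1$ be the order along $D_1$, and let $\mu_1:=v_1(D)$. Choose $\gamma$, and a section $\gamma'$ of $\omega_M\otimes L^b$, neither vanishing along $D_1$; and set $\gamma_0:=\gamma\gamma'\in H^0(M,L^{2b})$.

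\begin{stmt}{Lemma (1.2)}
{\rm(a)} If $t\ge k\ge1$ and $u\in H^0(kD,L^t)$, then $\gamma_0u$ extends to $M$.

{\rm(b)} Multiplication by $\gamma_0$ annihilates $H^1(M,L^m)$ for every $m\in\ZZ$.
\end{stmt}

\begin{proof}
By Kawamata--Viehweg vanishing, $H^1(M,\omega_M\otimes L^{t+b}(-kD))=0$ for $t\ge k\ge0$. So in (a) the section $\gamma'u$ extends; and (b) follows for $m\ge0$. For $m<0$ we have $H^1(M,L^m)=0$.
\end{proof}

Set $\omega:=\pi_*\omega_M$. Grauert--Riemenschneider vanishing and Serre duality give
\begin{equation*}
H^{n-1}\bigl(X,\omega\otimes L^{-m}(kD)\bigr)^*\cong H^1\bigl(M,L^m(-kD)\bigr),\tag{1.2.1}
\end{equation*}
compatibly with change of $k$ and with multiplication by sections.

\begin{stmt}{Lemma (1.3)}
In Theorem $(0.4)$, $(1)$ implies $(2)$; and $(2)$ implies that $D\subset M$ is connected.
\end{stmt}

\begin{proof}
The direct limit over $k$ of the finite-dimensional spaces dualized in (1.2.1) is $H^{n-1}(U,\omega\otimes L^{-m})$. If it vanishes, then for each $k$ there is an $N$ such that $H^1(M,L^m(-ND))\to H^1(M,L^m(-kD))$ is zero. This gives $\EE(m,k,N)$.

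Suppose (2) holds and $D$ is the disjoint union of two nonempty closed sets. The fibers of $\pi$ being connected, each set contains a prime divisor of $X$. Let $x\in H^0(X,L)$ be general, and apply (2) to the section which is $x^{m_0}$ near the first set and $0$ near the second. We get a nonzero section of $L^{m_0}$ with order at least $k_0>m_0\delta$ along a prime divisor of $X$, which is impossible.
\end{proof}

For a section $u$ over $KD$, an inequality $v_1(u)\ge r$ with $r\le K$ refers to any local lifting of $u$ to $M$.

\begin{stmt}{Lemma (1.4)}
If $D\subset M$ is connected, there is an integer $c_0\ge\mu_1$ with the following property. Let $t\ge0$, $k\ge1$, $K\ge c_0(t+k)$, and $u\in H^0(KD,L^t)$. If $v_1(u)\ge c_0(t+k)$, then $u$ vanishes on $kD$.
\end{stmt}

\begin{proof}
Write $D=\sum\mu_iD_i$ on $M$, and let $r_i$ be the minimum of $K\mu_i$ and the order of $u$ along $D_i$. If $r_l<K\mu_l$, then $u$ induces a nonzero section of $L^t(-\sum r_iD_i)|_{D_l}$. So for a fixed ample divisor $A$ on $M$,
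\[
\sum_{i\ne l}r_i\,(D_i\cdot D_l\cdot A^{n-2})\le t\,(L\cdot D_l\cdot A^{n-2})-r_l\,(D_l^2\cdot A^{n-2}).
\]
Hence there is a constant $c$ such that $r_i\le c(t+r_l)$ whenever $D_i$ meets $D_l$. For $r_l=K\mu_l$ such an inequality is trivial. By connectedness there is an integer $c'\ge1$ with $r_1\le c'(t+r_l)$ for all $l$. Take $c_0=c'\max\mu_l$.
\end{proof}

Say that a coherent $\cO_X$-module $\cF$ satisfies $\LV_i$ (\emph{linear vanishing in degree $i$}) if there is a $C$ as in (0.4)(4) for this particular $i$. The property is preserved by tensoring with a power of $L$. By the long exact cohomology sequence, it is also preserved under extensions. Recall that every coherent $\cF$ has a finite filtration with quotients $\cO_Z\otimes L^a$, where $Z$ is an integral closed subscheme of its support and $a\in\ZZ$.

\begin{stmt}{Lemma (1.5)}
Let $i\ge1$. If the support of $\cF$ has dimension at most $i$, and each of its $i$-dimensional components meets $D$, then $\cF$ satisfies $\LV_i$.
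\end{stmt}

\begin{proof}
We may assume $\cF=\cO_Z$ with $Z$ integral of dimension $i$. If $Z\subset D$, take $C=2$. Otherwise $D\cdot L^{i-1}\cdot Z>0$. The dualizing sheaf of $Z$ embeds in some $L^a|_Z$, so the dual of $H^i(Z,L^m(CjD))$ embeds in $H^0(Z,L^{a-m}(-CjD))$. For large $C$ and $|m|\le j$ this last group vanishes, the sheaf having negative degree.
\end{proof}

\section*{2. Proof of Theorems (0.3) and (0.4): outline}

\para{(2.1).} The heart of Theorem (0.4) is the implication $(2)\Rightarrow(3)$. Let $f$ be a section of $L^m$ on a very thick neighborhood of $D$. In \S3 we show that $f$ is very close to a simple root $\eta$ of a polynomial of controlled height. On the covering of $X$ defined by $\eta$, the branch which follows $f$ is then nearly disjoint from the other branches above $D$. In \S4 this near-disconnection is turned, by (2) and a vanishing theorem, into an actual idempotent function; so the covering is trivial and $\eta$ is rational. A similar argument shows that $\eta$ has no poles, and that \emph{every prime divisor of $X$ meets $D$}.

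Granting this, let us finish the proof of (0.4). Clearly $(3)\Rightarrow(2)$ and $(4)\Rightarrow(1)$. In view of (1.3), it remains to deduce (4) from (2) and (3).

By (1.5), $\LV_i$ holds for all $\cF$ when $i\ge n$, and $\LV_{n-1}$ holds for all $\cF$ supported in dimension $<n$. Since $\gamma$ embeds $\omega\otimes L^{-b}$ in $\cO_X$ with torsion cokernel, it suffices to prove $\LV_{n-1}$ for $\omega$. The cokernel of $\gamma_0\colon\omega\otimes L^{-2b}\to\omega$ is torsion too. So after $j$ is multiplied by a constant, any class in $H^{n-1}(X,\omega\otimes L^{-m}(jD))$ becomes a multiple of $\gamma_0$. By (1.2.1), we need then only show that for $|m+2b|\le j$ the map
\[
\gamma_0\colon H^1\bigl(M,L^m(-CjD)\bigr)\longrightarrow H^1\bigl(M,L^{m+2b}(-jD)\bigr)
\]
is zero. For $\sigma$ in the source, (1.2)(b) shows that $\gamma_0\sigma$ is the coboundary of a section of $L^{m+2b}$ over $CjD$. By (3), the restriction of this section to $jD$ extends to $M$, whence the assertion.

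\para{(2.2).} In \S5 we add estimates for norms to (0.4)(4). The result is that in the situation (0.2), if $\cd(U)\le n-2$, then for $L$ replaced by a suitable power,
\begin{equation*}
H^{n-1}\bigl(U\an,(L^m)\an\bigr)=0\qquad(m\in\ZZ).\tag{2.2.1}
\end{equation*}
Theorem (0.3) follows from this and from Siu's theorem \cite{Si}: on a complex space of dimension $d$, coherent cohomology vanishes in degrees $>d$, and also in degree $d$ if there is no compact $d$-dimensional irreducible component.

Indeed, we may replace $U$ by a closed subscheme structure on the support of $\cF$. A complete subvariety of $U$ has dimension at most $\cd(U)$. So Siu's theorem disposes of the degrees $i\ge n$. It remains to consider $i=n-1>\cd(U)$; and there it disposes of all sheaves supported in dimension $<n$.

If $U$ is normal and integral, it occurs in a situation (0.2): take a projective closure, blow up the boundary, and normalize. The filtration recalled before (1.5) and (2.2.1) then give the result for every $\cF$. In general, filtering $\cF$, we may assume $U$ integral and $\cF$ invertible. Let $\nu\colon U'\to U$ be the normalization, so that $\cd(U')\le\cd(U)$. A nonzero section of the conductor, twisted by an ample sheaf, gives an injection $\nu_*\cF'\to\cF$ with $\cF'$ invertible and with torsion cokernel. The result for $\cF'$ implies the result for $\cF$.

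\section*{3. Approximation by algebraic sections}

In this section and the next we assume (0.4)(2), and we fix an $N$ for which $\EE(m_0,k_0,N)$ holds. We consider integers $j\ge1$, $0\le m\le j$ and $K$, and a section $f\in H^0(KD,L^m)$. Let $\cP_t$ be the space of polynomials
\[
P(Y)=\sum_i g_iY^i,\qquad g_i\in H^0(X,L^{t-im}).
\]
Then $\cP_t\cP_{t'}\subset\cP_{t+t'}$, and for $P\in\cP_t$ the value $P(f)$ is a section of $L^t$ over $KD$.

Fix a general closed point $o\in D_1$, a trivialization of $L$ near $o$, and local coordinates $z_1,\dots,z_n$ at $o$ such that $z_1$ defines $D_1$. Let $\tilde f\in\cO_{X,o}$ be a lifting of $f$.

\begin{stmt}{Proposition (3.1)}
For every integer $B\ge1$ there is a $C$, independent of $j$, $m$, $K$ and $f$, with the following property. If $K\ge Cj$, there exist $t$ with $j\le t\le Cj/B$ and $P\in\cP_t$ such that
\[
v_1\bigl(P(\tilde f)\bigr)\ge Bt\qquad\text{and}\qquad v_1\bigl(P'(\tilde f)\bigr)\le t.
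\]
\end{stmt}

\begin{proof}
The \emph{exponent} of a nonzero power series in $z_1,\dots,z_n$ is its lexicographically least multidegree. Exponents add under multiplication, and the first coordinate of the exponent is $v_1$. The $z_l$ are quotients of sections of a power of $L$, with a denominator not vanishing at $o$. So there is an $a\ge1$ such that for all $\kappa\ge1$ and $t\ge a\kappa$, every element of $\{0,\dots,\kappa\}^n$ is the exponent of a section of $L^t$. Set
\[
t_0=(a+2b+1)j,\qquad t_{i+1}=2t_i+a,\qquad\kappa_i=2^ij,\qquad\ell_i=2^iB(t_0+a)\ge Bt_i.
\]
Let $V_i$ be the space of $P\in\cP_{t_i}$ with $v_1(P(\tilde f))\ge\kappa_i$, and let $\overline V_i$ be its image in $\cO_{X,o}/(z_1^{\ell_i})$ under $P\mapsto P(\tilde f)$. If $\ell_i\le K$, this map factors through the sections of $L^{t_i}$ on the subscheme $\ell_iD_1$ of $M$. Hence
\[
\dim\overline V_i\le\sum_{l<\ell_i}h^0\bigl(D_1,L^{t_i}(-lD_1)\bigr)\le c\,\kappa_i^n,
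\]
where $c$ depends only on $B$ and the data (0.2). Let $I=\lceil2^nc\rceil$, and take $C$ so that $\ell_{I+1}\le Cj$. The numbers $\dim\overline V_i/\kappa_i^n$ $(0\le i\le I+1)$ lie in $[0,c]$, so they cannot increase by $2^{-n}$ or more at every step. Thus for some $i\le I$,
\begin{equation*}
\dim\overline V_{i+1}-2^n\dim\overline V_i<\kappa_i^n.\tag{3.1.1}
\end{equation*}

Let $W\subset V_{i+1}$ be spanned by the polynomials $gQ^2$ with $g\in H^0(X,L^a)$ and $Q\in V_i$. The set $S$ of exponents of nonzero elements of $\overline V_i$ has $\dim\overline V_i$ members. The image of $W$ in $\overline V_{i+1}$ contains elements having each of the $2^n|S|$ distinct exponents $2\sigma+\varepsilon$, with $\sigma\in S$ and $\varepsilon\in\{0,1\}^n$. By (3.1.1), this image has codimension less than $\kappa_i^n$. Moreover $v_1(P'(\tilde f))\ge\kappa_i$ for all $P\in W$.

Put $t=t_{i+1}$, so that $t-m-2b\ge a\kappa_i$ and $t-2b\ge\kappa_{i+1}$. For each exponent in $\{0,\dots,\kappa_i-1\}^n$ choose a section $h\in\gamma_0H^0(X,L^{t-m-2b})$ having that exponent. By (1.2)(a) there is a $g\in H^0(X,L^t)$ which agrees with $hf$ on $\kappa_{i+1}D$. The polynomials $hY-g$ span a subspace of $V_{i+1}$ of dimension $\kappa_i^n$, and each nonzero member $P_0$ of this subspace has $v_1(P_0')<\kappa_i$. Some such $P_0$ has the same image in $\overline V_{i+1}$ as some $P_1\in W$. Take $P=P_0-P_1$.
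\end{proof}

Let $\cK$ be the function field of $X$, and $\widehat\cO$ the completion of the local ring of $D_1$. By (1.3), the constant $c_0$ of (1.4) is available.

\begin{stmt}{Corollary (3.2)}
For every integer $A\ge1$ there is a $C$ with the following property. If $K\ge Cj$, there exist $t\ge j$ with $c_0(1+A)t\le K$, a polynomial $P\in\cP_t$ irreducible over $\cK$, and a root $\eta\in\widehat\cO$ of $P$, such that:
\begin{enumerate}
\item[(a)] $P(f)$ vanishes on $AtD$;
\item[(b)] $v_1(\eta-\tilde f)\ge c_0(1+A)t$;
\item[(c)] $v_1(P'(\eta))\le2\delta t$.
\end{enumerate}
\end{stmt}

\begin{proof}
Apply (3.1) with $B=c_0(1+A)+1$, and call the resulting polynomial $Q$. By Hensel's lemma $Q$ has a root $\eta$ satisfying (b), with $v_1(Q'(\eta))\le t$. Let $g$ be the leading coefficient of $Q$, and write $Q=PR$, where $P$ is $g$ times the minimal polynomial of $\eta$ and $R$ is monic.

By Gauss's lemma at each prime divisor of $X$, the coefficients of $P$ are regular; so $P\in\cP_{t'}$ for some $t'\le t$. By the same lemma, the coefficients of $R$ have $v_1\ge-v_1(g)\ge-t\delta$. Since $Q'(\eta)=P'(\eta)R(\eta)$, we get (c). Multiplying $P$ by a section of $L^{t-t'}$ not vanishing along $D_1$, we may assume $P\in\cP_t$. Finally $P(\tilde f)$ is divisible by $\tilde f-\eta$, so (a) follows from (b) and (1.4).
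\end{proof}

\section*{4. Approximate idempotents}

Condition (2) concerns a single invertible sheaf. The next lemma makes it apply to many sheaves at once, with the same $N$.

\begin{stmt}{Lemma (4.1)}
Let $q\colon X'\to X$ be a projective morphism and $\cG$ a coherent sheaf such that $H^i(X',\cG\otimes L^l)=0$ for all $i>0$ and $l\ge2$. Set $\cF=q_*\cG$. Then for every $\cO_X$-linear map $\Phi\colon\cF\to\pi_*(L^b|_{ND})$ there is a map $\varphi\colon\cF\to L^b$ which agrees with $\Phi$ on $k_0D$.
\end{stmt}

\begin{proof}
The Leray spectral sequence for $l\gg0$ shows that $R^iq_*\cG=0$ for $i>0$. Hence $\cF$ is $(n+2)$-regular in the sense of Castelnuovo--Mumford. Therefore the module $\bigoplus_{l\ge n+2}H^0(X,\cF\otimes L^l)$ over $\operatorname{Sym}H^0(X,L)$ is generated by a basis $(\xi_i)$ of its lowest component, with linear relations \cite{EG}.

By $\EE(m_0,k_0,N)$ there are $\varphi_i\in H^0(X,L^{m_0})$ agreeing with $\Phi(\xi_i)$ on $k_0D$. If $\sum x_i\xi_i=0$ is a linear relation, then $\sum x_i\varphi_i$ is a section of $L^{m_0+1}$ vanishing on $k_0D$. It is zero, because $k_0>(m_0+1)\delta$. So $\xi_i\mapsto\varphi_i$ defines $\varphi$.
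\end{proof}

\begin{stmt}{Proposition (4.2)}
If $A>6\delta N$, then the polynomial $P$ in $(3.2)$ has degree $1$.
\end{stmt}

\begin{proof}
Let $d$ be the degree, and suppose $d\ge2$. Choose a smooth projective model $X'$ of $\cK':=\cK(\eta)$ with a morphism $p\colon X'\to M$. Regard $\eta$ and $P'(\eta)$ as rational sections of $L^m$ and $L^{t-m}$ on $X'$, and set
\[
\Theta:=\dv P'(\eta),\qquad D':=p^*D,\qquad\Delta:=\frac{3N}{At}\,\Theta,\qquad\cG:=\omega_{X'}(-\lfloor\Delta\rfloor).
\]
We may assume that $\eta$ or $1/\eta$ is regular at each point, and that the supports of $\Theta$ and $D'$ together form a divisor with simple normal crossings. The $\QQ$-divisor $\Delta$ is $\QQ$-linearly equivalent to $\varepsilon L$ with $0\le\varepsilon\le1$. So by Kawamata--Viehweg vanishing, $\cG$ satisfies the hypothesis of (4.1) with $q=\pi p$.

\smallskip
\emph{Step 1: separating the branch.} Let $E$ be a component of $D'$, of multiplicity $\mu_E$. Call $E$ \emph{active} if $\ord_E\Theta<At\mu_E/3$, that is, if $\ord_E\Delta<N\mu_E$. Call $E$ \emph{near} if it is active and $\ord_E(\eta-\tilde f)>At\mu_E/2$. Here $\tilde f$ denotes any local lifting of $f$; the choice does not matter, as $K\ge At$.

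If $E$ is near, then $\eta$ is regular at every point of $E$. For otherwise $1/\eta$ would vanish at such a point, whereas $\tilde f/\eta=1$ on $E$.

We claim that \emph{an active component $E'$ meeting a near component $E$ is near.} Work at a general point of $E\cap E'$, where $E$ and $E'$ have equations $z$ and $z'$, and $P'(\eta)$ is a unit times $z^\alpha z'^\beta$. With $u=\eta-\tilde f$, Taylor's formula gives a regular function $w$ such that
\[
P(\tilde f)=-u\,\bigl(P'(\eta)-uw\bigr).
\]
Since $\ord_Eu>\alpha$, the function $z^{-\alpha}(P'(\eta)-uw)$ is regular, and modulo $z$ it is a unit times $z'^\beta$. Hence $\ord_{E'}(P'(\eta)-uw)\le\beta<At\mu_{E'}/3$. By (3.2)(a), $\ord_{E'}u>2At\mu_{E'}/3$, as claimed.

Let $W$ be the union of the near components. It has a neighborhood on which $\eta$ is regular and which meets no other active component. There $\Delta\ge0$, so we have a natural map $\cG\to\omega_{X'}|_{ND'}$; and this map vanishes off $W$. Extend it by zero to all of $X'$. Since $R^1p_*\omega_{X'}=0$, we can form the composite
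\[
p_*\cG\longrightarrow p_*(\omega_{X'}|_{ND'})=(p_*\omega_{X'})|_{ND}\xrightarrow{\ \Tr\ }\omega_M|_{ND}\xrightarrow{\ \gamma\ }L^b|_{ND}.
\]
Let $\Phi$ be its direct image on $X$, and let $\varphi$ be as in (4.1). At the generic point, $\varphi=\gamma\Tr(e\,\cdot\,)$ for a unique $e\in\cK'$.

\smallskip
\emph{Step 2: valuations of $e$.} Let $v$ range over the valuations of $\cK'$ extending $\ord_H$ for some prime divisor $H$ of $X$. Each is a multiple of the order along a prime divisor of $X'$, so $v(\Theta)$ and $v(\Delta)$ make sense. Let $n_v$ be the local degree, and set
\[
w_v:=n_v\deg H,\qquad h(v):=\max(0,v(\Delta))+\ord_H\gamma.
\]
Taking norms, we have $\sum w_vv(\xi)=0$ for $\xi\in\cK'^*$, and $\sum w_vv(\Theta)=d(t-m)\delta$. Now $v(\Theta)\ge(d-1)\min(0,v(\eta))$. By Gauss's lemma, $-\sum_{v|H}n_v\min(0,v(\eta))$ is at most the order along $H$ of the leading coefficient of $P$. So the negative terms of $\sum w_vv(\Theta)$ total at most $dt\delta$ in absolute value, and the positive ones at most $2dt\delta$. Thus
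\begin{equation*}
\sum_vw_vh(v)\le d\,(2\delta+b')<dk_0/2.\tag{4.2.1}
\end{equation*}

The embedding of $\cK'$ in the fraction field of $\widehat\cO$ gives a valuation $v_0$ above $D_1$, with $n_{v_0}=1$. By (3.2)(b),(c) its divisor is near, and $h(v_0)<1$. No other divisor above $D_1$ is near. Indeed, it would give a second root $\eta_1$ of $P$, in an extension of $\widehat\cO$, with $v_1(\eta-\eta_1)>At/2$; and $P'(\eta)$ is divisible by $\eta-\eta_1$, contrary to (c). So after completion at $D_1$, the map $\Phi$ is the reduction of $\gamma\Tr(\epsilon\,\cdot\,)$, where $\epsilon_{v_0}=1$ and $\epsilon_v=0$ for the other $v|D_1$.

Above the generic point of $H$ the map $X'\to X$ is finite, and the trace identifies $\omega_{X'}$ with $\mathcal{H}om(\cO_{X'},\omega_X)$. The regularity of $\varphi$, and its agreement with $\Phi$ on $k_0D$, therefore give
\begin{equation*}
v(e)\ge-h(v)\quad\text{for all }v,\qquad v(e-\epsilon_v)\ge k_0-h(v)\quad\text{for }v|D_1.\tag{4.2.2}
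\end{equation*}

\smallskip
\emph{Step 3.} By (4.2.2), $v(e^2-e)\ge-2h(v)$ for all $v$, and $v(e^2-e)\ge k_0-2h(v)$ for $v|D_1$. If $e^2\ne e$, summing with the weights $w_v$ gives $0\ge dk_0-2\sum w_vh(v)$, against (4.2.1). So $e$ is $0$ or $1$; and $e=1$, since $v_0(e-1)>0$. Then (4.2.2) says that $h(v)\ge k_0$ for every $v\ne v_0$ above $D_1$. Hence $(d-1)k_0<dk_0/2$, contradicting $d\ge2$.
\end{proof}

\begin{stmt}{Proposition (4.3)}
Let $H\not\subset D$ be a prime divisor of $X$, let $t\ge1$, and let $g\in H^0(X,L^t)$ not vanish along $H$. Then there is a point of $D\subset M$ at which $g\notin\cI_H+\cI_D^{Nt}$. In particular $H$ meets $D$.
\end{stmt}

\begin{proof}
Suppose there is no such point. Let $p\colon X'\to M$ be a projective birational morphism such that $X'$ and the strict transform $H'$ of $H$ are smooth, and let $D'=p^*D$. On $H'$ the $\QQ$-divisor $\Delta=\frac1t\dv(g|_{H'})$ satisfies $\Delta\ge ND'|_{H'}$. So its multiplier ideal $\cJ$ is contained in $\cO_{H'}(-ND')$. Let $\cG\subset\omega_{X'}(H')$ consist of the forms with residue in $\omega_{H'}\otimes\cJ$. From the exact sequence
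\[
0\to\omega_{X'}\to\cG\to\omega_{H'}\otimes\cJ\to0
\]
and the theorems of Kawamata--Viehweg and Nadel, $\cG$ satisfies the hypothesis of (4.1).

We have $\cG\subset\omega_{X'}+\omega_{X'}(H'-ND')$, and the two summands intersect in $\omega_{X'}(-ND')$. So the restriction map $\omega_{X'}\to\omega_{X'}|_{ND'}$ extends to $\cG$. Choose $\gamma$ vanishing along neither $D_1$ nor $H$. As before we get $\Phi$, and then a map $\varphi\colon(\pi p)_*\cG\to L^b$ which on the subsheaf $\omega$ agrees with $\gamma$ on $k_0D$. Since $k_0>b'$, the difference $\varphi|_\omega-\gamma$ is zero. But at the generic point of $H$ the sheaf $(\pi p)_*\cG$ is $\omega(H)$, which $\gamma$ does not map into $L^b$.
\end{proof}

\para{(4.4). Proof of $(2)\Rightarrow(3)$ in Theorem (0.4).} Fix an integer $A$ exceeding both $6\delta N$ and $\delta+N(1+\delta(b+1))$. Let $C$ be as in (3.2), let $K=Cj$, and suppose first that $m\ge0$. By (4.2), $P=hY-g$ and $\eta=g/h$; and $g=hf$ on $AtD$.

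Suppose that $\eta$ has a pole along a prime divisor $H$ of $X$. Put $r=\ord_Hg$, so that $r\le t\delta$ and $r<\ord_Hh$. At every point of $D\subset M$ we then have
\[
g\in\cI_H^{r+1}+\cI_D^{At}.
\]
As $At>r$, this is impossible if $H\subset D$. If $H\not\subset D$, choose $\partial\in H^0(M,T_M\otimes L^b)$ generically transversal to $H$, and $x\in H^0(X,L)$ not vanishing along $H$. The formula $\nabla u=x^{l+1}\partial(u/x^l)$ defines a first-order differential operator $L^l\to L^{l+b+1}$ on $M$. The section $\nabla^rg$ of $L^{t+r(b+1)}$ does not vanish along $H$, and it lies in $\cI_H+\cI_D^{At-r}$ at every point of $D$. By the choice of $A$, this contradicts (4.3).

Thus $\eta\in H^0(X,L^m)$, since $X$ is normal. By (3.2)(b), $v_1(\eta-f)\ge c_0(m+j)$. So $f=\eta$ on $jD$, by (1.4).

If $m<0$, let $x\in H^0(X,L)$ be general. By the case $m=0$, the function $x^{-m}f$ is constant on $jD$. The constant is $0$, because $x$ vanishes somewhere on $D$. As $x$ is not a zero-divisor on $jD$, we have $f=0$ there. \qed

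\medskip
With (2.1), this completes the proof of Theorem (0.4).

\section*{5. Exponential bounds}

Here we assume $\cd(U)\le n-2$ and prove (2.2.1). Constants implied by the symbol $O$ are independent of $j$ and $m$. For a multi-index $\alpha$ we write $\partial^{[\alpha]}=\partial^\alpha/\alpha!$.

\para{(5.1).} After replacing $L$ by a power, we can choose sections $x_0,\dots,x_n$ of $L$ without common zero, such that each of the open sets $\{x_0\ne0\}$ and $\{x_1\ne0\}$ admits an \'etale map to $\mathbb A^n$. Indeed, take $x_0$ vanishing wherever some fixed generically \'etale rational map to $\mathbb A^n$ is undefined or not \'etale. Since $X$ is normal, there is a second such map which is \'etale at the generic points of $\dv x_0$. Choose $x_1$ similarly for it, with $\dv x_0$ and $\dv x_1$ having no common component. Pass to powers of equal degree, and take the other $x_i$ general.

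Let $H_i=\dv x_i$ and $H_J=\sum_{i\in J}H_i$. For $J\ne\emptyset$ the divisor $D+H_J$ is ample, so its complement $U_J$ is affine. The \v Cech complex of $L^m$ on $U$ is the union of the finite-dimensional subcomplexes
\[
\cC^p_j(m):=\bigoplus_{|J|=p+1}H^0\bigl(X,L^m(jD+jH_J)\bigr),
\]
with differential $\dd$. We call $j$ the \emph{level}, and $m$ the \emph{twist}.

\begin{stmt}{Lemma (5.1.1)}
For $p\ge n-1$ and $|m|\le j$, every cocycle in $\cC^p_j(m)$ is the coboundary of a cochain of level $O(j)$.
\end{stmt}

\begin{proof}
By (0.4)(4), its class vanishes in $H^p(X,G)$, where $G=L^m(CjD)$. By Fujita vanishing there is an $l\ge j$, with $l=O(j)$, such that all the sheaves $G(lH_J)$, $J\ne\emptyset$, are acyclic. These sheaves form a Koszul resolution of $G$, so their sections compute $H^p(X,G)$.
\end{proof}

Fix Hermitian metrics on $L$ and $\cO_X(D)$, and a small closed ball $\Omega$ in the smooth locus of $X$, disjoint from $D$ and the $H_i$. For a cochain $u$, let $\|u\|$ be the supremum on $\Omega$ of the lengths of its components. For $|m|\le j$ and $u\in\cC^p_j(m)$ we have the Bernstein--Walsh inequality:
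\begin{equation*}
\text{on any fixed compact subset of $U_J$,}\qquad|u_J|\le e^{O(j)}\|u\|.\tag{5.1.2}
\end{equation*}
To see this, regard $u_J$ as a holomorphic section of $L^m(jD+jH_J)$ on $M$. Then $j^{-1}\log|u_J|$ is plurisubharmonic relative to a fixed K\"ahler form, and such functions, normalized to have supremum $0$, form a compact set in $L^1(M)$ \cite{GZ}. In particular, changing $\Omega$ changes the norms only by factors $e^{O(j)}$.

\begin{stmt}{Proposition (5.2)}
For $p\in\{n-1,n\}$ and $|m|\le j$, every cocycle $z\in\cC^p_j(m)$ is of the form $\dd w$, with $w$ of level $O(j)$ and $\|w\|\le e^{O(j)}\|z\|$.
\end{stmt}

We need an arithmetic lemma, to take care of transcendental coefficients in the equations of $X$. For $0\ne g\in\ZZ[\lambda_1,\dots,\lambda_q]$, let $s(g)$ be the sum of the degree and the logarithmic Mahler measure of $g$. Then $s(g)\ge0$ and $s(gg')=s(g)+s(g')$. By Mahler's inequality, the logarithm of the $\ell^1$-norm of a complex polynomial lies between its logarithmic Mahler measure and that measure plus $q\deg g$.

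\begin{stmt}{Lemma (5.3)}
Let $\theta\in\CC^q$ have algebraically independent coordinates, and let $c,\epsilon>0$. There is a $C$ such that for all $j\ge1$ and all nonzero $g\in\ZZ[\lambda]$ with $s(g)\le cj$,
\[
\max_{|\nu|\le\epsilon j}\bigl|\partial^{[\nu]}g(\theta)\bigr|\ge e^{-Cj}.
\]
\end{stmt}

\begin{proof}
For $\ell\ge0$, let $\mu_\ell(g)$ be the mean of $\log|g|$ over the torus $|\lambda_i-\theta_i|=e^{-\ell}$. We show by induction on $q$ that for each $\varepsilon\in(0,1]$ there is a $C$ with
\begin{equation*}
\mu_\ell(g)\ge-s(g)\,(\varepsilon\ell+C)\qquad\text{for all $\ell\ge0$ and $g\ne0$.}\tag{5.3.1}
\end{equation*}
This is clear for constants. Both sides are additive in $g$, so we may assume $g$ irreducible, of degree $l\ge1$ in $\lambda_q$. Put $s=s(g)\ge l$. Only finitely many $g$ have $s<4/\varepsilon$, and for them $\mu_\ell(g)\ge\log|g(\theta)|>-\infty$. So assume $s\ge4/\varepsilon$.

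The resultant $R$ of $g$ and $\partial g/\partial\lambda_q$ is a nonzero integral polynomial in $q-1$ variables, with $s(R)\le c_1ls$ for a constant $c_1\ge1$. Suppose (5.3.1) fails for $g$, with some $C\ge q$. Then $\log|g|\le-s(\varepsilon\ell+C-q)$ on the polydisc of radius $e^{-\ell}$ about $\theta$. By Cauchy's inequality, for $i\le\varepsilon s/2$ the coefficient of $(\lambda_q-\theta_q)^i$ in $g$ is at most $\exp(-s(\varepsilon\ell/2+C-q))$ there.

Write $R$ as a Sylvester determinant, of size $2l-1$, with respect to the variable $\lambda_q-\theta_q$. All its entries are at most $e^{O(s)}$ on the polydisc. At least $\min(2l-1,\lfloor\varepsilon s/2\rfloor)\ge\varepsilon l/4$ of its columns involve only the small coefficients just mentioned, multiplied by integers at most $s$. Hence
\[
\mu_\ell(R)\le c_2ls-\tfrac14\varepsilon ls\,(\varepsilon\ell/2+C-q),
\]
with $c_2$ independent of $g$, $\ell$ and $C$. For large $C$ this contradicts the inductive hypothesis, applied to $R$ with $\varepsilon^2/8c_1$ in place of $\varepsilon$. This proves (5.3.1).

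Now take $\varepsilon\le\epsilon/2c$. By (5.3.1), $|g|\ge\exp(-\epsilon\ell j/2-O(j))$ somewhere on the torus. The Taylor terms of $g$ at $\theta$ of order $>\epsilon j$ contribute at most $\exp(-\epsilon\ell j+O(j))$. For a large fixed $\ell$, this is less than half the lower bound. The lemma follows.
\end{proof}

The next lemma is Proposition (5.2) up to a small power of $x_0$ or $x_1$.

\begin{stmt}{Lemma (5.4)}
Let $a\in\{0,1\}$, $p\in\{n-1,n\}$, and $0<\zeta\le1$. For $|m|\le j$ and $\zeta j\le\rho\le j$, and for every cocycle $z\in\cC^p_j(m)$, we have $x_a^\rho z=\dd w$, with $w$ of level $O(j)$ and $\|w\|\le e^{O(j)}\|z\|$. The implied constants may depend on $\zeta$.
\end{stmt}

\begin{proof}
By (5.1.1) we may assume that $j$ is large. Identify $L^m$ with $\cO_X(mH_a)$. The components of cochains are then rational functions, and multiplication by $x_a$ becomes the inclusion $\cC_j(m)\subset\cC_j(m+1)$.

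\smallskip
\emph{Step 1: coordinates.} Let $y=(y_1,\dots,y_n)$ be \'etale on $\{x_a\ne0\}$, and let $o$ be a point outside $D$ and the $H_i$. We may assume $y(o)=0$. All these data are defined over a field $\Bbbk=\QQ(\theta,\vartheta)\subset\CC$, where $\theta=(\theta_1,\dots,\theta_q)$ is a transcendence basis and $\vartheta$ is integral over $\ZZ[\theta]$. Until the end of Step 3, cochains are defined over $\Bbbk$; Lemma (5.1.1) remains valid for them.

The function field $\Bbbk(X)$ has commuting derivations $\partial_i=\partial/\partial y_i$ and $\partial'_l=\partial/\partial\theta_l$, which preserve the coordinate ring of $\{x_a\ne0\}$. Looking at orders of poles, we find an integer $c\ge1$ such that each of the operators $y_i$, $\partial_i$, $\partial'_l$ maps $\cC_j(m)$ into $\cC_{j+1}(m+c)$. These operators commute with $\dd$.

Denote by $\tau_\iota(u)$ the Taylor coefficients at $o$, with respect to $y$, of the components of a cochain $u$. The functionals $\tau_\iota$ commute with the $\partial'_l$. The multiplicity of a divisor at $o$ is at most its degree. So cochains of level and twist $O(j)$ are determined by the $\tau_\iota$ of order $O(j)$, and these are $O(j^n)$ in number.

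For each $J$ choose generators of the $\Bbbk$-algebra of functions on $U_J$, and an index $i\in J$. A \emph{monomial} of twist $m$ is a cochain with a single nonzero component, in some place $J$, that component being $(x_i/x_a)^m$ times a product of generators. The number of generators in the product is its \emph{weight}. A monomial of weight $O(j)$ has level $O(j)$. Conversely, the section ring of $D+H_J$ being finitely generated, cochains of level and twist $O(j)$ are linear combinations of monomials of weight $O(j)$ and the same twist.

The ring $\Lambda=\ZZ[\theta,\vartheta]$ has a basis over $\ZZ[\theta]$ consisting of powers of $\vartheta$. The \emph{size} of an element is the largest of the degrees and logarithmic $\ell^1$-norms of its coordinates. We use two standard facts.

(i) The Taylor coefficients of order $O(j)$ of the monomials of weight and twist $O(j)$ have a common denominator in $\Lambda$, of size $O(j)$, and the numerators have size $O(j)$.

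This is Eisenstein's estimate. The generators and the $(x_i/x_a)^{\pm1}$ are rational functions, regular at the origin, of $y$ and of one power series $W(y)$ without constant term. That series satisfies an equation $W=F(y,W)$, where $F$ is a polynomial with $F(0,0)=F_W(0,0)=0$. By recursion, its coefficients of order $l$ are integral polynomials in the coefficients of $F$, of degree $O(l)$ and $\ell^1$-norm $e^{O(l)}$. Such bounds pass to products and quotients.

(ii) The element $\vartheta$, the generators, and the $(x_i/x_a)^{\pm1}$ extend to holomorphic functions of $(\lambda,y)$ on a fixed polydisc about $(\theta,0)$, in such a way that $\partial'_l$ and $\partial_i$ become the partial derivatives.

This follows from the implicit function theorem. Thus monomials of weight and twist $O(j)$, and elements of $\Lambda$ of size $O(j)$, are bounded by $e^{O(j)}$ on a smaller polydisc.

\smallskip
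\emph{Step 2: an auxiliary operator.} Let $r=\lfloor\zeta j/5c\rfloor$. By (5.1.1), the cocycles in $\cC^p_{j+2r}(m+2cr)$ lie in a space $Z$ having a basis of $O(j^n)$ elements $\dd\mathsf e$, where the $\mathsf e$ are monomials of weight $O(j)$ and twist $m+2cr$. Consider operators
\[
T=\sum_{|\alpha|+|\beta|\le r}t_{\alpha\beta}\,y^\alpha\partial^{[\beta]}\qquad(t_{\alpha\beta}\in\Bbbk).
\]
Since $T\dd\mathsf e=\dd T\mathsf e$, the space $TZ$ lies in the span of the $\dd\mathsf e_\nu$, where $\mathsf e_\nu$ runs through the monomials of twist $m+3cr$ and of a certain weight $O(j)$. As the $\tau_\iota$ separate the elements of $Z$, for every $T$ there are $h_{\iota\nu}\in\Bbbk$ such that
\begin{equation*}
Tu=\sum_\iota\tau_\iota(u)\,\dd\psi_\iota\quad(u\in Z),\qquad\text{where }\psi_\iota=\sum_\nu h_{\iota\nu}\mathsf e_\nu.\tag{5.4.1}
\end{equation*}
Let $u$ run through the basis of $Z$, and take Taylor coefficients. Then (5.4.1) becomes a system of $O(j^{2n})$ homogeneous linear equations in the unknowns $t_{\alpha\beta}$ and $h_{\iota\nu}$. By (i), we may take its coefficients in $\Lambda$, of size $O(j)$.

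Let $R$ be its rank. Since the system is solvable for every $T$, there are $R$ unknowns $h_{\iota\nu}$ whose columns are independent. Set the other $h_{\iota\nu}$ equal to zero, and keep $R$ independent equations. The result is a system of $R=O(j^{2n})$ equations in $R+R'$ unknowns, where $R'=\binom{r+2n}{2n}$; and every nonzero solution has $T\ne0$. The ratio $R/R'$ is bounded.

Seek the unknowns in $\Lambda$, with coordinates of degree less than $Bj$ in each $\theta_l$. For a large constant $B$ we obtain a system over $\ZZ$, with coefficients bounded by $e^{O(j)}$, in which the number of unknowns is $j^{O(1)}$ and exceeds the number of equations by a fixed factor $>1$. By Siegel's lemma it has a nonzero solution bounded by $e^{O(j)}$. Thus (5.4.1) holds with $T\ne0$, and with all $t_{\alpha\beta}$ and $h_{\iota\nu}$ in $\Lambda$, of size $O(j)$.

\smallskip
\emph{Step 3: commutators.} Let $g=t_{\alpha\beta}$ be a nonzero coefficient with $|\alpha|+|\beta|$ maximal. Multiplying the solution by the adjugate of $g$, we may assume $g\in\ZZ[\theta]$. Commuting $T$ repeatedly with the $y_i$ and the $\partial_i$ gives the operator identity
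\[
g=\sum_{\mu\le\alpha,\ \nu\le\beta}(-1)^{|\mu|+|\nu|}\binom\beta\nu\,\partial^{[\alpha-\mu]}\,y^\nu\,T\,y^{\beta-\nu}\,\partial^{[\mu]}.
\]
Apply it to a cocycle $u\in\cC^p_{j+r}(m+cr)$, and use (5.4.1). A Taylor coefficient of $y^{\beta-\nu}\partial^{[\mu]}u$ is either zero or a binomial coefficient times a Taylor coefficient of $u$. So we obtain
\begin{equation*}
g\,u=\sum_\iota\tau_\iota(u)\,\dd\chi_\iota,\tag{5.4.2}
\end{equation*}
where $\iota$ has order $O(j)$, and the $\chi_\iota$ are independent of $u$, of level $O(j)$ and twist $m+4cr$. By (ii) and Cauchy's inequality they are bounded by $e^{O(j)}$ on a fixed polydisc.

Apply $\partial'_l$ to (5.4.2), and subtract the same identity for $\partial'_lu$. This replaces $g$ and $\chi_\iota$ by $\partial'_lg$ and $\partial'_l\chi_\iota$, at the cost of lowering the admissible level of $u$ by $1$ and its twist by $c$. By induction, for all $|\nu|\le r$ and all cocycles $u\in\cC^p_j(m)$,
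\begin{equation*}
(\partial'^{[\nu]}g)\,u=\sum_\iota\tau_\iota(u)\,\dd\bigl(\partial'^{[\nu]}\chi_\iota\bigr).\tag{5.4.3}
\end{equation*}

\smallskip
\emph{Step 4.} The identity (5.4.3) is $\Bbbk$-linear in $u$, so it holds for the complex cocycle $z$. By (5.3) we can choose $\nu$ so that $|\partial'^{[\nu]}g|\ge e^{-O(j)}$. By Cauchy's inequality and (5.1.2), $|\tau_\iota(z)|\le e^{O(j)}\|z\|$ and $\|\partial'^{[\nu]}\chi_\iota\|\le e^{O(j)}$. The cochains $\partial'^{[\nu]}\chi_\iota$ have level $O(j)$ and twist at most $m+5cr\le m+\rho$. Dividing (5.4.3) by $\partial'^{[\nu]}g$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition $(5.2)$]
If $p=n$, then $z=x_0^jz'$ with $z'\in\cC^n_{2j}(m-j)$. Apply (5.4) to $z'$, with $\zeta=1/2$.

Let $p=n-1$. Every $J$ with $|J|=n$ contains $0$ or $1$. So $z=x_0^jz_0+x_1^jz_1$, where $z_0,z_1\in\cC^{n-1}_{2j}(m-j)$ have norm at most $e^{O(j)}\|z\|$. Since $\dd z=0$, there is a $\xi\in\cC^n_{3j}(m-2j)$ with $\dd z_0=x_1^j\xi$ and $\dd z_1=-x_0^j\xi$. By the case $p=n$ we have $\xi=\dd\xi'$, where $\xi'$ has level $C_1j$ for a constant $C_1\ge2$, and $\|\xi'\|\le e^{O(j)}\|z\|$. Then
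\[
z=x_0^j\,(z_0-x_1^j\xi')+x_1^j\,(z_1+x_0^j\xi'),
\]
and the expressions in parentheses are cocycles of level $C_1j$. Apply (5.4) to each, with $\zeta=1/C_1$.
\end{proof}

\para{(5.5). Proof of (2.2.1).} Fix $m$. The $U_J\an$ are Stein, so the cohomology in question is that of the complex of holomorphic \v Cech cochains. Call a sequence $(u_j)$ of algebraic cochains \emph{rapid} if $u_j$ has level $O(j)$ and $\|u_j\|^{1/j}\to0$. By (5.1.2), the series $\sum u_j$ then converges to a holomorphic cochain. Conversely, every holomorphic cochain is such a sum: embed each $U_J$ as a closed subvariety of an affine space, extend the components to entire functions, and take their homogeneous expansions.

Let $z=\sum z_j$ be a holomorphic $(n-1)$-cocycle, with $(z_j)$ rapid, and let $Z_j=z_1+\dots+z_j$. Since $\dd Z_j=-\sum_{i>j}\dd z_i$, the sequence $(\dd Z_j)$ is rapid. By (5.2) with $p=n$, we have $\dd Z_j=\dd\xi_j$ for a rapid sequence $(\xi_j)$. With $Z_0=\xi_0=0$, the cocycles
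\[
u_j=(Z_j-\xi_j)-(Z_{j-1}-\xi_{j-1})
\]
form a rapid sequence with sum $z$. By (5.2) with $p=n-1$, we have $u_j=\dd w_j$ for a rapid sequence $(w_j)$. Hence $z=\dd\sum w_j$. \qed

\medskip
With (2.2), this completes the proof of Theorem (0.3).

\end{document}
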